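\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\DeclareMathOperator{\PG}{PG}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\At}{\widetilde{A}_2}
\newcommand{\Ct}{\widetilde{C}_2}
\newcommand{\Gt}{\widetilde{G}_2}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Exotic building lattices of fixed order]{Existence of Infinitely Many Exotic Building Lattices of Fixed Order}
\author{Claude}
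\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A two-dimensional Euclidean building has order $q$ if every edge lies in
$q+1$ triangles, and is exotic if it is not the Bruhat--Tits building of an
algebraic group. The known constructions of exotic buildings with a cocompact
lattice give only finitely many of each order. We show that there are
infinitely many, in type $\At$ for every prime power $q$, and in types $\Ct$
and $\Gt$ for every odd prime power $q\geq5$. They are obtained by prescribing
a Singer subgroup, or a suitable involution, as the stabilizer of one vertex in
an arithmetic lattice, and relabelling the orbits on the link of that vertex.
The same method shows that every projective plane of prime power order is a
vertex link in a building with a cocompact lattice.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{generalized $m$-gon of order $q$}, where $q\geq2$, is a $(q+1)$-regular
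bipartite graph of diameter $m$ and girth $2m$. For $m=2$ it is a complete
bipartite graph, and for $m=3$ it is the incidence graph of a projective plane.
Consider a simply connected simplicial $2$-complex whose vertices have types
$0,1,2$, with one vertex of each type in every triangle. It is a
\emph{building of order $q$} if the link of each vertex of type $i$ is a
generalized $m_i$-gon of order $q$. Here $(m_0,m_1,m_2)$ is $(3,3,3)$,
$(4,4,2)$ or $(6,3,2)$, and the building is accordingly of \emph{type} $\At$,
$\Ct$ or $\Gt$. This agrees with the usual definition by a theorem of
Tits~\cite{T81}. A \emph{cocompact lattice} is a group of automorphisms with
finite stabilizers and finitely many orbits on vertices.

The classical examples are the Bruhat--Tits buildings of simple algebraic
groups over local fields, and all others are called \emph{exotic}.
Tits~\cite{T86} showed that irreducible locally finite Euclidean buildings of
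dimension three or more are never exotic. In dimension two, free constructions
give uncountably many exotic buildings~\cite{BP,Ro86}, but do not supply
lattices.

Exotic buildings that do have a cocompact lattice have been sought since the
work of Kantor~\cite{K81,K86} and Ronan~\cite{Ro84} in the 1980s. Further
examples are given in~\cite{Barre,CMSZ,Essert,Loue,R17,TW,W}. In particular,
Radu~\cite{R19} proved that the lattices built from Singer cycles by
Essert~\cite{Essert} give a number of exotic $\At$-buildings that grows
superexponentially with~$q$. Each of these constructions has a bounded number
of vertex orbits, and so yields finitely many buildings of a given order. To
our knowledge, it has remained open whether there are infinitely many of any
one order. In type $\Gt$ we know only of sporadic examples, such as the one
arising from the Lyons group~\cite{K81}.

We settle the question in all three types.

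\begin{theorem}\label{main}
For every prime power $q$, there are infinitely many pairwise nonisomorphic
exotic buildings of type $\At$ and order $q$ that admit a cocompact lattice.
If $q$ is odd and $q\geq5$, the same is true in types $\Ct$ and\/ $\Gt$.
\end{theorem}

Our approach is modelled on the discovery of $q$-Steiner systems by Braun,
Etzion, \"Osterg{\aa}rd, Vardy and Wassermann~\cite{BEOVW}. They prescribed the
normalizer of a Singer subgroup and passed to the Kramer--Mesner incidence
structure between orbits. There the problem becomes small, and its many
solutions lift to nonisomorphic designs. We prescribe a Singer subgroup at a
single vertex. Its link then collapses to two vertices joined by $q+1$ edges,
and every labelling of these edges by a difference set lifts to a projective
plane. We place such a vertex in a very large quotient of a Bruhat--Tits
building and change the labelling. The resulting building has defects, which a
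local invariant detects, but also large regions without any.

Several ingredients come from earlier work. The freedom in labelling a Singer
quotient was used by Essert~\cite{Essert}, following Ronan~\cite{Ro84}, in
quotients with three vertices. Our invariants are relatives of the spheres of
radius two studied in~\cite{CMSZ,T90,W} and of the projectivity groups used by
Radu~\cite{R19}. Altering a deep finite cover of an arithmetic space along a
small locus is an idea of Gromov and Thurston~\cite{GT}.

The method has other consequences. The lattices in Theorem~\ref{main} fall into
infinitely many quasi-isometry classes for each order. We also show that every
projective plane of prime power order occurs as a link in a building with a
cocompact lattice. Kantor~\cite{K86} had asked for a non-Desarguesian example,
and the only one we know of is Radu's~\cite{R17}, for the Hughes plane of
order~$9$.

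Section~\ref{sec:aut} introduces the groups that we prescribe and the two local
invariants. Section~\ref{sec:twist} carries out the relabelling and proves
Theorem~\ref{main}. The further consequences are in Section~\ref{sec:related},
and Section~\ref{sec:conc} lists some open problems.

\section{Automorphisms of buildings}\label{sec:aut}

Lattices will preserve types, but isomorphisms between buildings need not. We
make each triangle Euclidean, with angles $\pi/m_i$ and longest side $1$. A
building is then a CAT(0) space~\cite{BH}. The link $\Lk(x)$ has the edges at
$x$ as its vertices and the triangles at $x$ as its edges. We write $T(e)$ for
the set of triangles on an edge $e$. The same notation is used in quotient
complexes, where links may have parallel edges. For Bruhat--Tits buildings and
their links we refer to~\cite{T79}.

Let $v=q^2+q+1$. A \emph{Singer subgroup} of $\PGL_3(q)$ is a cyclic group of
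order $v$ acting regularly on the points and on the lines of $\PG(2,q)$. It
identifies the points with $\Z_v$ and the lines with the translates $D+b$ of a
difference set $D$ of size $q+1$. The orbit of the flag $(a,D+b)$ is determined
by its \emph{label} $a-b\in D$. Thus the Kramer--Mesner matrix~\cite{KM} of
points against lines has the single entry $q+1$, and the quotient of the
incidence graph consists of two vertices joined by $q+1$ edges, labelled by $D$.

The following result is due to Capdeboscq, Rumynin and Thomas~\cite{CRT}, who
build on Cartwright and Steger~\cite{CS}.

\begin{theorem}\label{thm:CRT}
For every prime power $q$, the group $\PGL_3(\F_q((t)))$ contains a
type-preserving cocompact lattice in which each vertex stabilizer is cyclic of
order $v$ and acts on the link as a Singer subgroup.
\end{theorem}

This lattice is finitely generated and linear, hence residually finite by
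Malcev's theorem. In the other two types, an involution takes the place of the
Singer subgroup.

\begin{lemma}\label{lem:inv}
Let $q$ be odd, and let $G$ be the split group $\SO_5$ or $G_2$. There is a
local field $k$ with residue field\/ $\F_q$ such that the building $X$ of
$G(k)$ has a residually finite cocompact lattice $\Lambda$ with the following
property. Some involution $s\in\Lambda$ fixes a vertex $o$ whose link is
complete bipartite, and acts freely on $\Lk(o)$.
\end{lemma}

\begin{proof}
Choose a totally real number field $F$ with a place $\fp$ of residue field
$\F_q$, and let $k=F_\fp$. Choose totally positive $\delta,\varpi\in F$ such
that, in $k$, the element $-\delta$ is a nonsquare unit and $\varpi$ is a
uniformizer. Over $k$, the quadratic form
$\langle1,\delta,\varpi,\varpi\delta\rangle$ is anisotropic and
$\langle1,\delta,1,\delta\rangle$ is hyperbolic. We define an $F$-form of $G$
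and an involution $s$ in it.

For $\SO_5$, take the form
$\langle1,\varpi,\varpi\delta\rangle\perp\langle\varpi,\varpi\delta\rangle$,
which is split over $k$. Let $s$ act as $1$ on the first summand and as $-1$ on
the second. Its spinor norm $\delta$ has even valuation, so $s$ preserves types.

For $G_2$, let $H$ be the quaternion algebra with norm form
$\langle1,\delta,\varpi,\varpi\delta\rangle$. Take the automorphism group of
the octonion algebra $H\oplus H\ell$ with $\ell^2=-1$, which splits over $k$;
see~\cite{SV}. Let $s$ act as $1$ on $H$ and as $-1$ on $H\ell$. All of
$G_2(k)$ preserves types.

In both cases the group is compact at every archimedean place. Fix a basis of
eigenvectors of $s$. The $F$-points that are integral away from $\fp$ form a
cocompact lattice in $G(k)$ by~\cite{Borel}. Its type-preserving subgroup
$\Lambda$ contains $s$, and is residually finite by Malcev's theorem. Both
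eigenspaces of $s$ are anisotropic over $k$. Hence the centralizer of $s$ in
$G(k)$ is compact, and its centralizer in $\Lambda$ is finite.

Suppose that $s$ fixes an edge. In a generalized $m$-gon of order $q$, each
vertex has $q^{m-1}$ opposite vertices, and this number is odd. So a fixed edge
can always be continued in a straight line by another fixed edge, and $s$ fixes
infinitely many vertices $x_1,x_2,\ldots$. Passing to a subsequence, we find
$\lambda_i\in\Lambda$ with $\lambda_ix_i=x_1$. The elements
$\lambda_is\lambda_i^{-1}$ lie in the finite stabilizer of $x_1$, so infinitely
many of them coincide. As the $\lambda_i$ are distinct, the centralizer of $s$
in $\Lambda$ is infinite, a contradiction.

Now $s$ fixes the midpoint of $x$ and $sx$ for any $x$, so it fixes a vertex
$o$. It acts freely on $\Lk(o)$, since it fixes no edge. This link is not a
projective plane, because $v$ is odd. If it were a generalized quadrangle or
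hexagon, one class of its vertices would be the set of singular points of a
quadratic space of dimension $5$ or $7$ over $\F_q$, on which $s$ acts
linearly with square $1$. Some eigenspace would have dimension at least $3$,
and would contain a singular point. Hence $\Lk(o)$ is complete bipartite.
\end{proof}

We next pass to a subgroup in which the prescribed symmetry is isolated.

\begin{lemma}\label{lem:deep}
Let $\Lambda$ be a residually finite cocompact lattice on a building $X$. Let
$S\leq\Lambda$ be a nontrivial subgroup that fixes a vertex $o$ and acts freely
on $\Lk(o)$. There is a constant $c>0$ such that, for every $R>0$, some
subgroup $\Gamma\geq S$ of finite index in $\Lambda$ satisfies the following.
\begin{enumerate}
\item The stabilizer of $o$ in $\Gamma$ is $S$, and every other point within
distance $R/2$ of $o$ has trivial stabilizer.
\item Some open ball of radius $cR$ is disjoint from its images under all
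nontrivial elements of\/ $\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $E=\{\lambda\in\Lambda\setminus S: d(o,\lambda o)\leq R\}$ is finite,
and $1\notin ES$. Choose a normal subgroup $N$ of finite index that avoids $ES$,
and let $\Gamma=NS$. Every $\gamma\in\Gamma\setminus S$ moves $o$ by more than
$R$, so
\begin{equation}\label{eq:far}
d(x,\gamma x)>R-2d(o,x)\qquad\text{for all }x\in X.
\end{equation}
By compactness, there is $\theta\in(0,\pi]$ such that every nontrivial $s\in S$
moves every direction at $o$ through an angle at least $\theta$. The CAT(0)
inequality gives
\begin{equation}\label{eq:near}
d(x,sx)\geq2\sin(\theta/2)\,d(o,x).
\end{equation}
Part (1) follows from (\ref{eq:far}) and (\ref{eq:near}). So does part (2),
with $c=\frac14\sin(\theta/2)$ and a center at distance $R/4$ from $o$.
\end{proof}

The action of a lattice is recorded by a \emph{complex of groups} over the
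quotient, and the \emph{local development} at a vertex recovers the link
upstairs~\cite[Chap.~III.C]{BH}. Conversely, we have the following case of the
developability theorem~\cite[Theorem~III.C.4.17]{BH}. Its curvature hypothesis
holds because a generalized $m$-gon has girth $2m$.

\begin{theorem}\label{thm:dev}
Let $K$ be a finite connected complex of triangles, each with one vertex of
each type, and let $\cK$ be a complex of finite groups over $K$. Suppose that,
at every vertex of type $i$, the link in the local development is a generalized
$m_i$-gon of order $q$. Then $\cK$ arises from the action of a group on a
building of order $q$, with quotient $K$.
\end{theorem}

If some triangle carries the trivial group, this action is faithful, and the
group is a cocompact lattice. The projection to $K$ is a covering map over the
open set of points with trivial local group.

We need only one feature of the definition of $\cK$. Let $x$ be a vertex with
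group $S_x$, and suppose that all edges and triangles at $x$ carry the trivial
group. The remaining data at $x$ are the twisting elements: one element of
$S_x$ for each incident pair consisting of an edge and a triangle at $x$. They
are subject to no conditions, and they do not affect the local developments at
other vertices. They describe a regular covering of graphs
\begin{equation}\label{eq:cover}
\Delta_x\longrightarrow\Lk(x)
\end{equation}
with deck group $S_x$, where $\Delta_x$ is the link in the local development.
Every such covering can be obtained in this way.

We now define the invariants that will distinguish our buildings. Let $y$ be a
vertex of a building of type $\At$. For a triangle $f$ at $y$, let $\Omega_f$
be the set of the $q$ other triangles on the side of $f$ opposite to $y$. Given
a neighbor $u$ of $y$, view $\Lk(u)$ as a projective plane in which the edge
$[u,y]$ is a point $Y$. The triangles $f$ on $[u,y]$ correspond to the lines
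through $Y$, and $\Omega_f$ corresponds to the points other than $Y$ on such a
line. A line not through $Y$ meets each of these lines once, and so defines a
\emph{word} in $\prod_{f\ni u}\Omega_f$. Let $C_u$ be the set of these $q^2$
words. A \emph{section} at $y$ is a tuple $(x_f)\in\prod_{f\ni y}\Omega_f$ such
that
\begin{equation}\label{eq:section}
(x_f)_{f\ni u}\in C_u
\end{equation}
for every neighbor $u$ of $y$. We denote the number of sections by $\nu(y)$.

Recall that the vertices of the building of $\PGL_3(\F_q((t)))$ are the
homothety classes of $\cO$-lattices in $\F_q((t))^3$, where $\cO=\F_q[[t]]$.
The neighbors of $[E]$ are the points and lines of the projective plane of
$E/tE$. All vertices have the same value of $\nu$, which we call $\nu_0$.

\begin{lemma}\label{lem:section}
In the building of\/ $\PGL_3(\F_q((t)))$, let $u_0$ be a neighbor of $y$ that is
a line of\/ $\Lk(y)$.
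\begin{enumerate}
\item Every word of $C_{u_0}$ extends to a section at $y$.
\item A tuple that satisfies \textup{(\ref{eq:section})} for all $u\neq u_0$ is
a section.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $y=[\cO^3]$. Let $V=\F_q^3\subset\cO^3$. A point $P=\langle p\rangle$
and a line $L$ of the plane of $V$ give the neighbors $E_P=P+t\cO^3$ and
$E_L=L+t\cO^3$. For a flag $f=(P,L)$, the triangles in $\Omega_f$ have third
vertices
\[
tE_L+\cO(p+t\xi),\qquad \xi\in V,
\]
and only the coset $\xi+L$ matters. Thus $\Omega_f=\Hom(P,V/L)$.

The words at $E_P$ come from the vertices $tE_P+\cO(p+t\xi)$. They are the
tuples induced by a single element of $\Hom(P,V/P)$. The words at $E_L$ come
from the complements of $t\cO^3/tE_L$ in $E_L/tE_L$. They are the tuples induced
by a single element of $\Hom(L,V/L)$. Every endomorphism of $V$ therefore
induces a section, and this proves (1).

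For (2), write a tuple as a scalar function $x(p,\ell)=\ell(x_f(p))$, where
$p\in V$ and $\ell\in V^*$ are nonzero, $\ell(p)=0$, and
$f=(\langle p\rangle,\ker\ell)$. It is homogeneous of degree one in each
variable. Condition (\ref{eq:section}) at a point says that $x(p,\cdot)$ is
linear, and at a line it says that $x(\cdot,\ell)$ is linear.

Let $W$ be a $2$-dimensional space over $\F_q$. A function $\varphi$ on
$W\setminus\{0\}$ that is homogeneous of degree one is linear if and only if
\begin{equation}\label{eq:test}
\sum_{\langle w\rangle}\varphi(w)g(w)=0
\quad\text{for all forms $g$ of degree $q-2$,}
\end{equation}
where the sum is over the $q+1$ points. Indeed, a form of degree $q-1$ sums to
zero over $W$, and hence over the points. So linear functions satisfy
(\ref{eq:test}). There are no other solutions, because (\ref{eq:test}) imposes
$q-1$ independent conditions on a space of dimension $q+1$.

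Let $u_0$ correspond to $\ker\ell_0$. Take forms $g$ on $V$ and $h$ on $V^*$ of
degree $q-2$, with $h(\ell_0)\neq0$, and sum $x(p,\ell)g(p)h(\ell)$ over all
flags. Summing first over $\ell$ gives zero, by (\ref{eq:test}). Summing first
over $p$, every line other than $\ker\ell_0$ contributes zero. Hence
$\ker\ell_0$ also contributes zero, for every $g$, and $x(\cdot,\ell_0)$ is
linear.
\end{proof}

In types $\Ct$ and $\Gt$, let $z$ be a vertex whose link is complete bipartite,
with parts $A$ and $B$. For an edge $e=[z,u]$, the stabilizer of $e$ in
$\Aut(\Lk(u))$ induces a permutation group on $T(e)$. Let $M(e)$ be the last
term of the derived series of that group. If $e\in A$, then $T(e)$ is naturally
identified with $B$. We call $z$ \emph{coherent} if the groups $M(e)$, $e\in A$,
coincide in $\Sym(B)$, and likewise with $A$ and $B$ exchanged.

\begin{lemma}\label{lem:coherent}
Let $q\geq5$. In the buildings of Lemma~\ref{lem:inv}, each $M(e)$ is
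$\PSL_2(q)$ in its natural action, and each vertex with complete bipartite link
is coherent.
\end{lemma}

\begin{proof}
Let $e=[z,u]\in A$. The link of $u$ is the polygon of a split group of type
$A_2$, $B_2$ or $G_2$ over $\F_q$. Its automorphisms fixing $e$ induce a
subgroup of $\mathrm{P\Gamma L}_2(q)$ on $T(e)$; see~\cite{VM}. Hence
$M(e)\leq\PSL_2(q)$.

The reductive quotient at $z$ is split of type $A_1\times A_1$. So $G(k)$ has a
subgroup that fixes $z$, fixes $A$ pointwise, and induces on $B$ a group
$M_B\cong\PSL_2(q)$. This subgroup fixes $e$ and acts on $\Lk(u)$. Since $M_B$
is perfect, we get $M_B\leq M(e)$, and thus $M(e)=M_B$ for all $e\in A$. The
argument for $B$ is the same.
\end{proof}

We call a vertex \emph{defective} if, in type $\At$, its value of $\nu$ differs
from $\nu_0$, or if, in the other types, its link is complete bipartite and it
is not coherent. This property is preserved by isomorphisms, and depends only on
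the closed ball of radius $2$ about the vertex. The Bruhat--Tits buildings in
Lemmas~\ref{lem:section} and~\ref{lem:coherent} have no defective vertices.

\section{Twisting the Kramer--Mesner quotient}\label{sec:twist}

Fix a type and an order $q$ as in Theorem~\ref{main}. In type $\At$, let $X$ and
$\Lambda$ be the building and lattice of Theorem~\ref{thm:CRT}, and let $S$ be
the stabilizer of a vertex $o$. In the other types, take $X$, $\Lambda$ and $o$
from Lemma~\ref{lem:inv}, and let $S=\langle s\rangle$. For $R\geq10$, choose
$\Gamma$ as in Lemma~\ref{lem:deep}. Let $K=X/\Gamma$, let $\cK$ be the
associated complex of groups, and denote images in $K$ by a bar.

The edges and triangles at $\bar o$ carry the trivial group. The covering
(\ref{eq:cover}) at $\bar o$ is the quotient map
\[
\rho\colon\Lk(o)\longrightarrow\Lk(o)/S=\Lk(\bar o).
\]
The graph $\Lk(\bar o)$ has parallel edges: all entries of its Kramer--Mesner
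matrix equal $q+1$ in type $\At$, and equal $2$ in the other types. Let $\tau$
be an automorphism of this graph that fixes every vertex. Then $\tau\rho$ is
another regular covering, with the same deck group and the same total space.

We \emph{twist} $\cK$ by replacing $\rho$ with $\tau\rho$ and changing nothing
else. All links in the local developments are still generalized polygons. By
Theorem~\ref{thm:dev}, we obtain a building $X_R$, of the same type and order as
$X$, and a cocompact lattice $\Gamma_R$ with $X_R/\Gamma_R=K$.

\begin{lemma}\label{lem:ball}
For every choice of $\tau$, the building $X_R$ contains an open ball of radius
$cR$ that is isomorphic to a ball of $X$.
\end{lemma}

\begin{proof}
Let $U$ be the ball in Lemma~\ref{lem:deep}(2), with center $x$. It projects
homeomorphically onto an open subset of $K$ on which all local groups are
trivial. Since $U$ is simply connected, the projection lifts to an open map
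$\iota\colon U\to X_R$. This map is a local isometry and respects cells and
types. It preserves distances, because $U$ is convex and local geodesics in a
CAT(0) space are geodesics.

The image of $\iota$ is open in the ball of radius $cR$ about $\iota(x)$. It is
also closed there, because the smaller closed balls about $x$ are compact. So
the image is the whole ball.
\end{proof}

It remains to choose $\tau$ so that it leaves a trace. We begin with type $\At$,
where $\tau$ is simply a permutation of the difference set $D$.

\begin{lemma}\label{lem:A2}
In type $\At$, there is a $\tau$ for which $X_R$ has a defective vertex.
\end{lemma}

\begin{proof}
Identify the points of $\Lk(o)$ with $\Z_v$, and let $y$ be the neighbor of $o$
given by the point $0$. Then $o$ is a line of $\Lk(y)$. We first describe the
set $C=C_o$ of words. The lines through $0$ are $D-i$ for $i\in D$, and the flag
$(j-i,D-i)$ has label $j$. So a line $L$ not through $0$ gives the function
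$\varphi\colon D\to D$ defined by
\[
L\cap(D-i)=\{\varphi(i)-i\}.
\]
Thus $C$ is a set of $q^2$ functions without fixed points. Any two of them agree
somewhere, since any two lines meet. For distinct $a,b\in D$, there is a unique
$\varphi_{ab}\in C$ that interchanges $a$ and $b$. It comes from the line
through $b-a$ and $a-b$.

We claim that $\tau C\tau^{-1}\neq C$ for some $\tau\in\Sym(D)$. Suppose not.
By uniqueness, $\varphi_{ab}$ then commutes with every permutation preserving
$\{a,b\}$. Take a third element $i\in D$, and let $j=\varphi_{ab}(i)$. Commuting
with the transposition $(a\,b)$ forces $j\notin\{a,b\}$. Commuting with all
permutations that fix $a,b,i$ then forces $D=\{a,b,i,j\}$. As $a,b,i$ were
arbitrary, $\varphi_{ab}=(a\,b)(i\,j)$ and $\varphi_{ai}=(a\,i)(b\,j)$. These
two functions agree nowhere, and the claim follows.

Twist by such a $\tau$, and let $y'$ be a vertex of $X_R$ over $\bar y$. By
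Lemma~\ref{lem:deep}(1), the vertex $y$, its neighbors other than $o$, and all
edges among its neighbors have trivial stabilizers in $\Gamma$. In particular,
$o$ is the only neighbor of $y$ over $\bar o$. The links of $y$ and $y'$ are
both identified with $\Lk(\bar y)$, and the sets $\Omega_f$ at $y$ and $y'$ are
identified with the same sets of triangles of $K$.

For a neighbor $u\neq o$, the set $C_u$ can be read off from $\Lk(\bar u)$, so
it is the same at $y$ and at $y'$. For the remaining neighbor, it is read off
from the covering of $\Lk(\bar o)$. It is therefore $C$ at $y$ and
$\tau C\tau^{-1}$ at $y'$.

By Lemma~\ref{lem:section}(2), the sections at $y'$ are exactly those sections
at $y$ whose word at $o$ lies in $\tau C\tau^{-1}$. Some word of $C$ lies
outside $\tau C\tau^{-1}$, and by Lemma~\ref{lem:section}(1) it extends to a
section at $y$. Hence $\nu(y')<\nu_0$.
\end{proof}

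\begin{lemma}\label{lem:C2G2}
In types $\Ct$ and $\Gt$, let $\tau$ interchange two parallel edges and fix all
the others. Then the vertices of $X_R$ over $\bar o$ are defective.
\end{lemma}

\begin{proof}
Let $o'$ be such a vertex. Identify $\Lk(o')$ with $\Lk(o)$, so that its
projection to $\Lk(\bar o)$ is $\tau\rho$. Let $A$ and $B$ be its parts. For
$e\in A$, the other endpoint of $e$ has trivial stabilizer, in $X$ and in $X_R$.
So in both buildings $M(e)$ is obtained by transporting one and the same
permutation group from $T(\bar e)$ to $B$. The transport uses $\rho$ in $X$ and
$\tau\rho$ in $X_R$. In $X$ it gives a group $M_B\cong\PSL_2(q)$ that does not
depend on $e$, by Lemma~\ref{lem:coherent}.

Choose $e_0,e_1\in A$ so that the two edges moved by $\tau$ are incident with
$\bar e_0$ but not with $\bar e_1$. This is possible because $S$ has
$(q+1)/2\geq2$ orbits on $A$. In $X_R$ we then have $M(e_1)=M_B$ and
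$M(e_0)=\sigma M_B\sigma$, where $\sigma$ is a transposition of $B$.

If $o'$ were coherent, $\sigma$ would normalize $M_B$. Since $M_B$ is
$2$-transitive, $\langle M_B,\sigma\rangle$ contains every transposition, so
$M_B$ would have index at most $2$ in $\Sym(B)$. But
$|M_B|\leq q(q^2-1)<(q+1)!/2$ for $q\geq5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\tau$ as in Lemma~\ref{lem:A2} or Lemma~\ref{lem:C2G2}, so that $X_R$
has a defective vertex. By Lemma~\ref{lem:ball}, it also has a ball of radius
$cR-3$ containing no defective vertex. For large $R$, this ball contains
vertices of every type. The automorphism group of a Bruhat--Tits building is
transitive on the vertices of each type, so $X_R$ is exotic.

Let $r(X_R)$ be the supremum, over all points of $X_R$, of the distance to the
nearest defective vertex. It is an isomorphism invariant, and it is finite
because $\Gamma_R$ is cocompact. Since $r(X_R)\geq cR-3$, the buildings $X_R$
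belong to infinitely many isomorphism classes.
\end{proof}

\section{Related results}\label{sec:related}

The proof shows that the buildings themselves become large, and not only the
quotients used to construct them. The graph distance to the set of defective
vertices is invariant under $\Aut(X_R)$, and it takes more and more values as
$R$ grows. So the number of orbits of $\Aut(X_R)$ on vertices tends to
infinity. The lattices can be told apart as well.

\begin{corollary}
For each type and order in Theorem~\ref{main}, the cocompact lattices on exotic
buildings form infinitely many quasi-isometry classes, and hence infinitely many
commensurability classes.
\end{corollary}

\begin{proof}
A cocompact lattice is quasi-isometric to its building. By a theorem of Kramer
and Weiss~\cite{KW}, quasi-isometric thick irreducible Euclidean buildings of
dimension at least two are isomorphic.
\end{proof}

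Bader, Caprace and L\'ecureux~\cite{BCL} proved that a cocompact lattice on an
exotic $\At$-building has finite image in every finite-dimensional linear
representation. So in type $\At$ and for large $R$, relabelling the link of one
vertex of $K$ turns the linear group $\Gamma$ into a group with no infinite
linear quotient.

We turn to non-Desarguesian links. Here we prescribe Singer subgroups at all
vertices of one type, and this leaves the other links completely free.

\begin{theorem}\label{thm:planes}
Let $\Pi$ be any projective plane whose order $q$ is a prime power. There is a
building of type $\At$ with a cocompact lattice in which every vertex of type
$0$ or $2$ has the incidence graph of\/ $\Pi$ as its link.
\end{theorem}

\begin{proof}
We construct a complex $K$. Take a vertex $x$ of type $0$, a vertex $z$ of type
$2$, and a vertex $y_P$ of type $1$ for each point $P$ of $\Pi$. Join each $y_P$
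to $x$ and to $z$ by single edges. Join $x$ to $z$ by one edge $e_L$ for each
line $L$ of $\Pi$. For each flag $(P,L)$, attach a triangle with sides
$[x,y_P]$, $[y_P,z]$ and $e_L$.

Both $\Lk(x)$ and $\Lk(z)$ are the incidence graph of $\Pi$. The link of $y_P$
consists of two vertices joined by $q+1$ edges, one for each line through $P$.
Any bijection between these lines and $D$ identifies $\Lk(y_P)$ with the
quotient of $\PG(2,q)$ by a Singer subgroup. Give each $y_P$ the group $\Z_v$
and the corresponding covering (\ref{eq:cover}), and give every other cell the
trivial group. Theorem~\ref{thm:dev} now provides the building and the lattice.
\end{proof}

Theorem~\ref{thm:planes} covers every finite projective plane known at present.
Radu's example~\cite{R17} has two properties that we do not claim: all its links
are non-Desarguesian, and its lattice is transitive on vertices.

\section{Discussion and open problems}\label{sec:conc}

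In types $\Ct$ and $\Gt$, we used that $q$ is odd to find the involution, and
that $q\geq5$ to detect the twist. For even $q$, an element of odd order
dividing $q+1$ is a natural substitute for the involution. For small $q$, an
analog of Lemma~\ref{lem:section} would be needed. We expect both restrictions
to be removable.

\begin{conjecture}
For every prime power $q$, there are infinitely many exotic buildings of order
$q$ with a cocompact lattice in each of the types $\Ct$ and\/ $\Gt$.
\end{conjecture}

All our lattices contain torsion, since the twist takes place at a vertex with
nontrivial stabilizer. We do not know whether they have torsion-free subgroups
of finite index. The question of whether infinitely many exotic buildings of one
order cover finite complexes therefore remains open.

It would also be interesting to combine Theorems~\ref{main}
and~\ref{thm:planes}. Does a given non-Desarguesian plane occur as a link in
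infinitely many buildings with cocompact lattices? And which generalized
quadrangles and hexagons occur at all?

\end{document}
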